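\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\I}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fG}{\mathfrak{G}}
\newcommand{\fK}{\mathfrak{K}}
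\newcommand{\hb}{\mathbf{b}}
\newcommand{\mm}{\mathsf{m}}
\newcommand{\dx}{\mathrm{d}}
\newcommand{\re}{\mathrm{e}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\cost}{cost}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}

\begin{document}
\title{LDP for the spectra of Kronecker matrices and polynomials\\ in sub-Gaussian Wigner matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We establish a joint large deviation principle, with speed $N$ and in the Hausdorff metric, for the spectra of finitely many self-adjoint polynomials with matrix coefficients in $N\times N$ sub-Gaussian Wigner matrices with regular tails. Gaussian and bounded entries are covered. For the largest eigenvalue of a Kronecker matrix, the rate function is the Gaussian one whenever the entries are sharp sub-Gaussian. This universality fails for general polynomials, already for a quadratic polynomial in Rademacher matrices.
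\end{abstract}

\section{Introduction}
An eigenvalue of a large Wigner matrix with light-tailed entries leaves the limiting spectrum only with exponentially small probability. The exponent is needed, for example, to count critical points of random landscapes~\cite{ABC}. For polynomials in several matrices, it quantifies the strong convergence theorem of Haagerup and Thorbj\o rnsen~\cite{HT}, and it is related to the microstates defined by operator norms that Voiculescu proposed in~\cite{Voi}.

\medskip
For one Gaussian matrix, the large deviation principle (LDP) for the largest eigenvalue is due to Ben Arous, Dembo and Guionnet~\cite{BDG}. Guionnet and Husson~\cite{GH} introduced tilting by spherical integrals and showed that sharp sub-Gaussian entries, such as Rademacher variables, give the same rate function. Other sub-Gaussian laws were treated by Augeri, Guionnet and Husson~\cite{AGH} and by Cook, Ducatez and Guionnet~\cite{CDG}. The latter paper proves a full LDP under mild technical conditions. Its rate function results from a competition between localized and delocalized perturbations.

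\medskip
For several matrices, the results that we know concern invariant ensembles. Austin~\cite{Austin} proved an LDP for the representation generated by independent Haar unitaries. Guionnet, Husson and Reker~\cite{GHR1} obtained the LDP for the largest eigenvalue of a Kronecker matrix
\begin{equation}\label{eq-kron}
A_0\otimes\Id_N+\sum_{j=1}^kA_j\otimes W_j
\end{equation}
built from GOE or GUE matrices $W_j$. In~\cite{GHR2}, the same authors treated polynomials in such matrices. They proved LDPs for the largest eigenvalue and the norm, and estimated the probability that the spectra of several polynomials meet given sets. They left open the probability that several norms are simultaneously close to prescribed values (see the discussion after Corollary~1.3 there).

\medskip
In this article, we remove the Gaussian assumption from the LDPs of~\cite{GHR1,GHR2} and strengthen their conclusion. We prove a joint LDP for the entire spectra of finitely many polynomials. This settles the question from~\cite{GHR2} just mentioned. We further show that the rate function of~\cite{GHR1} is valid for all sharp sub-Gaussian entries covered by our assumptions, whereas that of~\cite{GHR2} is not valid for Rademacher entries. Our rate function is the value of a control problem on Fock space. It does not involve $N$, but it is less explicit than the finite-dimensional Gaussian formulas of~\cite{GHR1,GHR2}.

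\medskip
The proof uses no spherical integrals. It starts from Marton's entry-by-entry coupling~\cite{Marton} and from the interpretation of relative entropy as the cost of an adapted drift, as in Bou\'e and Dupuis~\cite{BD}. Adapted drifts were used for random matrices at speed $N^2$ in~\cite{BCG,Dab,GJNP}. The role of perturbations localized on finitely many, or on about $\sqrt N$, coordinates was found in~\cite{AGH,CDG}. We call these hubs and cliques, as is customary for random graphs (see, e.g.,~\cite{HMS}). The description of a deviation as a compact perturbation of the limiting representation appears in~\cite{Austin}.

\subsection{Definition of the Model}
Let $\K=\R$ if $\beta=1$ and $\K=\C$ if $\beta=2$, and fix $k\geq1$. Let $\xi_{ab}=(\xi_{j,ab})_{j\leq k}$, $1\leq a\leq b\leq N$, be independent random vectors, with law $\mu$ on $\K^k$ for $a<b$ and law $\mu_{\rm d}$ on $\R^k$ for $a=b$. Set $\xi_{ba}=\overline{\xi_{ab}}$ and define the tuple $W=(W_1,\dots,W_k)$ by $(W_j)_{ab}=\xi_{j,ab}/\sqrt N$.

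\begin{assumption}[Assumptions on the entries]\label{assu}\leavevmode
\begin{itemize}
\item[(i)] The law $\mu$ is centered and invariant under complex conjugation. As a law on $\R^{\beta k}$, it has covariance $\beta^{-1}\Id$.
\item[(ii)] As $t\to\infty$, the vectors $\xi_{12}/t$ and $\xi_{11}/t$ satisfy LDPs with speed $t^2$ and good rate functions $\psi$ and $\psi_{\rm d}$.
\end{itemize}
\end{assumption}

By uniqueness of rate functions, $\psi$ and $\psi_{\rm d}$ are positively homogeneous of degree two. Being good, they are bounded below by $c|y|^2$, so the entries are sub-Gaussian. Condition (ii) holds for all bounded laws, with $\psi=\infty$ away from $0$. It holds for the GOE and GUE, with $\psi(y)=\frac\beta2|y|^2$ and $\psi_{\rm d}(y)=\frac\beta4|y|^2$. By the G\"artner--Ellis theorem, it also holds if the real coordinates $\zeta$ of an entry are independent and each $\theta^{-2}\ln\E\re^{\theta\zeta}$ has finite limits as $\theta\to\pm\infty$. Sub-Gaussianity alone does not imply an LDP, see the remark in Section~\ref{sect-rate}. The matrices $W_j$ are uncorrelated but need not be independent.

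\medskip
Fix self-adjoint non-commutative polynomials $P_1,\dots,P_r$ in $k$ variables with coefficients in $\C^{L\times L}$. The model~\eqref{eq-kron} is the case of degree one. For a tuple $Y$ of bounded self-adjoint operators, let
\[
\Sigma(Y):=\big(\Spec P_1(Y),\dots,\Spec P_r(Y)\big)\in\fK .
\]
Here $\fK$ is the space of $r$-tuples of nonempty compact subsets of $\R$, and its metric $d$ is the maximum of the Hausdorff distances. Unions and inclusions in $\fK$ are taken componentwise. We write $\Sigma_\infty$ for the value of $\Sigma$ at a free semicircular family.

\subsection{Statement of the Main Results}
Besides $\psi$ and $\psi_{\rm d}$, the rate function involves two Cram\'er transforms. Let $\Lambda(\theta)=\ln\int\re^{\Re\langle\theta,y\rangle}\mu(\dx y)$. For $y\in\K^k$, $h\geq0$ and a self-adjoint $\Gamma\in\K^{kh\times kh}$, set
\[
\Lambda^*(y):=\sup_\theta\{\Re\langle\theta,y\rangle-\Lambda(\theta)\},\qquad
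\Lambda_h^*(\Gamma):=\sup_{\Theta=\Theta^*}\Big\{\Tr\Theta\Gamma-\ln\int\re^{\langle z,\Theta z\rangle}\mu^{\otimes h}(\dx z)\Big\}.
\]

Next, for $M\geq1$, let $\cF$ be the full Fock space over $\K^{kM}$, with vacuum $\Omega$. It carries the free semicircular family $s=(s_{j,l})_{j\leq k,\,l\leq M}$, where $s_{j,l}$ is the sum of the left creation and annihilation operators of the basis vector $(j,l)$. We think of $l$ as time. Let $\cF_l\subset\cF$ be the Fock space over the basis vectors with time at most $l$, so that $\cF_0=\K\Omega$. For any family $x=(x_{j,l})$, we write
\[
\hat x_j:=M^{-1/2}(x_{j,1}+\dots+x_{j,M}).
\]
In particular, $\hat s$ is a free semicircular $k$-tuple. We let $s$ act on $\cF\otimes\cR$, where $\cR$ is a separable infinite-dimensional Hilbert space over $\K$, and identify $\cR$ with $\Omega\otimes\cR$. For a $k$-tuple $U$ of operators, $U(u,v)$ denotes the vector $(\langle u,U_jv\rangle)_{j\leq k}$, and $\|U\|_2^2=\sum_j\Tr U_j^*U_j$.

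\begin{definition}\label{def-scenario}
A \emph{scenario} consists of integers $h,m\geq0$ and $M\geq1$, a number $w>0$, and the following data on $\K^h\oplus(\cF\otimes\cR)$, where $e_1,\dots,e_h$ is the standard basis of $\K^h$:
\begin{itemize}
\item orthonormal vectors $f_1,\dots,f_m\in\cR$;
\item vectors $\hb_{j,a}\in\cR$, $j\leq k$, $a\leq h$, orthogonal to all $f_i$, with Gram matrix $\Gamma$;
\item a self-adjoint $k$-tuple $U$ supported on the span of the $e_a$ and $f_i$, with $U(f_i,f_i)=0$;
\item self-adjoint $k$-tuples $D_0,\dots,D_{M-1}$ of finite rank, such that $D_l$ has range in $\cF_l\otimes\cR$ and $D_l(f_i,f_{i'})=0$ for all $i,i'$.
\end{itemize}
We denote a scenario by the same letter as the associated tuple
\begin{equation}\label{eq-Y}
Y_j:=(0\oplus\hat s_j)+U_j+\sum_{a=1}^h(\hb_{j,a}e_a^*+e_a\hb_{j,a}^*)+\frac1M\sum_{l=0}^{M-1}D_{j,l}.
\end{equation}
Its cost is
\begin{align}
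\cost(Y):={}&\Lambda_h^*(\Gamma)+\sum_a\psi_{\rm d}(U(e_a,e_a))+\sum_{a<a'}\psi(U(e_a,e_{a'}))+\sum_{a,i}\psi(U(e_a,f_i))\nonumber\\
&+w^2\sum_{i<i'}\Lambda^*\Big(\frac{U(f_i,f_{i'})}{w}\Big)+\frac{\beta}{4M}\sum_{l=0}^{M-1}\|D_l\|_2^2.\label{eq-cost}
\end{align}
\end{definition}

The vectors $e_a$ stand for $h$ atypical rows (the hubs), whose cost is the first line of~\eqref{eq-cost}. The $f_i$ stand for $m$ sets of $w\sqrt N$ indices (the clique). The $D_l$ form a delocalized drift adapted to a discrete free Brownian motion. For $\mathsf S\in\fK$, we define
\begin{equation}\label{eq-J}
\cJ(\mathsf S):=\lim_{\eta\downarrow0}\ \inf\{\cost(Y):\ d(\Sigma(Y),\mathsf S)<\eta\}.
\end{equation}

\begin{theorem}\label{thm-main}
Let $\beta\in\{1,2\}$ and let Assumption~\ref{assu} hold. Then $\Sigma(W)$ satisfies an LDP in $\fK$ with speed $N$ and good rate function $\cJ$.
\end{theorem}

By contraction, the largest eigenvalues, smallest eigenvalues and norms of $P_1(W),\dots,P_r(W)$ satisfy a joint LDP. For a single polynomial $P$, the largest eigenvalue $\lambda_1(P(W))$ has the good rate function
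\[
\cI(x):=\inf\{\cJ(\mathsf S):\max\mathsf S=x\}.
\]
Our second result compares $\cJ$ and $\cI$ with the rate functions $\cJ^{\rm G}$ and $\cI^{\rm G}$ of independent GOE ($\beta=1$) or GUE ($\beta=2$) matrices.

\begin{theorem}\label{thm-univ}
Let Assumption~\ref{assu} hold.
\begin{itemize}
\item[(i)] The function $\cJ^{\rm G}$ is given by~\eqref{eq-J} with the infimum restricted to $h=m=0$. In particular, $\cJ\leq\cJ^{\rm G}$.
\item[(ii)] Suppose that the entries are sharp sub-Gaussian, in the sense that $\Lambda(\theta)\leq|\theta|^2/(2\beta)$ and $\psi_{\rm d}(y)\geq\frac\beta4|y|^2$ for all $\theta,y$. Let $P=A+B^*B$, where $A=A^*$ and $B$ are matrix polynomials of degree at most one. Then $\cI=\cI^{\rm G}$. This applies to every Kronecker matrix~\eqref{eq-kron}.
\item[(iii)] For $P=-x_1^2-x_2^2$ and two independent real Rademacher matrices, $\cI(0)\leq\ln4$, whereas $\cI^{\rm G}(0)=\infty$.
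\end{itemize}
\end{theorem}

\subsection{General Notation}
We write $[n]=\{1,\dots,n\}$. The norm of a tuple is the largest operator norm of its members, and its entries are vectors in $\K^k$. Real operators are complexified when needed. The projection onto a subspace $\cV$ is $\Pi_\cV$, and $\Pi_S$ projects onto the coordinate subspace $\K^S$. Constants $c,C>0$ do not depend on $N$.

Let $\cP_l$ be the algebra of polynomials over $\K$ in the variables $x_{j,l'}$ with $l'\leq l$, and let $\tau(p)=\langle\Omega,p(s)\Omega\rangle$. For $p\in\cP_M$, let $\tau_lp\in\cP_l$ be the polynomial for which $(\tau_lp)(s)\Omega$ is the projection of $p(s)\Omega$ onto $\cF_l$. The conditional expectation $\tau_l$ is a $\cP_l$-bimodule map, and $\tau_0=\tau$. If $x$ is a variable of time larger than $l$ and $p$ is a monomial, the Schwinger--Dyson equation for $\tau$ gives
\begin{equation}\label{eq-SD}
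\tau_l(xp)=\sum_{p=p_1xp_2}\tau(p_1)\,\tau_lp_2 .
\end{equation}

We use a few standard facts. The map $\Sigma$ is Lipschitz on bounded sets, with a constant independent of the Hilbert space. We have $\Lambda^*(y)\geq c|y|^2$ everywhere, while $\Lambda(\theta)\sim|\theta|^2/(2\beta)$ and $\Lambda^*(y)\sim\beta|y|^2/2$ at the origin. A net argument gives
\begin{equation}\label{eq-norm}
\P(\|W\|\geq t)\leq\re^{-cNt^2}\qquad(t\geq C),
\end{equation}
also after erasing any deterministic symmetric set of entries. Finally, the relative entropy satisfies
\begin{equation}\label{eq-DV}
\int\varphi\,\dx\Q\leq H(\Q|\P)+\ln\int\re^\varphi\dx\P,\qquad \ln\P(\cE)\geq-\frac{H(\Q|\P)+\ln2}{\Q(\cE)} .
\end{equation}

\section{Outline of the Argument}\label{sect-outline}
Theorem~\ref{thm-main} follows from two bounds, which are proved in Sections~\ref{sect-UB} and~\ref{sect-LB}.

\begin{proposition}[Upper bound]\label{prop-UB}
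Let $\cO\subset\fK$ be a Borel set and let $\kappa\in(0,\infty)$ satisfy $\limsup_N\frac1N\ln\P(\Sigma(W)\in\cO)>-\kappa$. For every $\eta>0$ there is a scenario $Y$ with $\cost(Y)\leq\kappa+\eta$ and $d(\Sigma(Y),\cO)\leq\eta$.
\end{proposition}

\begin{proposition}[Lower bound]\label{prop-LB}
For every scenario $Y$ and every $\eta>0$,
\[
\liminf_{N\to\infty}\frac1N\ln\P\big(d(\Sigma(W),\Sigma(Y))<\eta\big)\geq-\cost(Y).
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
By the two propositions, the $\limsup$ and the $\liminf$ of $\frac1N\ln\P(d(\Sigma(W),\mathsf S)<\eta)$ both tend to $-\cJ(\mathsf S)$ as $\eta\downarrow0$. This gives the weak LDP~\cite[Thm.~4.1.11]{DZ}. The compact subsets of a compact interval form a compact space, so~\eqref{eq-norm} gives exponential tightness.
\end{proof}

Both bounds rest on revealing the entries one at a time. Partition the off-diagonal pairs $\alpha=\{a,b\}$ into \emph{layers} $\cL_1,\dots,\cL_M$. For a matrix $F$, let $F^{(l)}$ be obtained by erasing all entries outside $\cL_l$. Order the pairs layer by layer, with the diagonal last, and write $\mu_\alpha$ for $\mu$ or $\mu_{\rm d}$ as appropriate.

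A \emph{strategy} generates couples $(\xi_\alpha,\xi^0_\alpha)$ in this order. It chooses a law $q_\alpha$ as a function of the previous couples, and draws $(\xi_\alpha,\xi^0_\alpha)$ from the maximal coupling of $q_\alpha$ and $\mu_\alpha$. Let $W$ and $W^0$ be the resulting tuples. Each $\xi_\alpha^0$ has law $\mu_\alpha$ and is independent of the past, so $W^0$ has the original law $\P$. By the chain rule and convexity, the law $\Q$ of $W$ satisfies
\begin{equation}\label{eq-chain}
H(\Q|\P)\leq\sum_\alpha\E H_\alpha,\qquad H_\alpha:=H(q_\alpha|\mu_\alpha).
\end{equation}
Any given $\Q$ is produced, with equality in~\eqref{eq-chain}, by taking its successive conditional laws as $q_\alpha$.

Let $\mm_\alpha$ be the mean of $q_\alpha$. The \emph{drift} $G$ is the self-adjoint tuple with off-diagonal entries $\mm_\alpha/\sqrt N$ and zero diagonal. We set
\[
X_{j,l}:=\sqrt M\,(W_j^0)^{(l)},
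\]
so that $\hat X$ is the off-diagonal part of $W^0$. Given $\delta>0$, the exceptional set is
\begin{equation}\label{eq-T}
T:=\Big\{a:\ \sum_{\alpha\ni a}H_\alpha>\delta N\ \text{ or }\ \max_{\alpha\ni a}\max\{|\xi_\alpha|,|\xi_\alpha^0|\}>\sqrt{\delta N}\Big\}.
\end{equation}
Our first tool says that, away from $T$, only the conditional means are visible in operator norm.

\begin{proposition}\label{prop-coupling}
Fix $M$ and $\kappa_0$, and let $N$ be large. Suppose that $\sum_\alpha\E H_\alpha\leq\kappa N$ with $\kappa\leq\kappa_0$, and let $1/\ln N\leq\delta\leq1$. With $\Pi=\Id-\Pi_T$, the following holds.
\begin{itemize}
\item[(i)] Off the diagonal, $c|\mm_\alpha|^2\leq\Lambda^*(\mm_\alpha)\leq H_\alpha$. Hence $\|G\|_2^2\leq\frac CN\sum_\alpha H_\alpha$, and the rows of $G$ outside $T$ have Euclidean norm at most $C\sqrt\delta$.
\item[(ii)] $\E|T|\leq C(\kappa+N^{-1})/\delta$.
\item[(iii)] $\E\|\Pi(W-W^0-G)^{(l)}\Pi\|^6\leq C\sqrt\delta$ for all $l$, and $\E\|\Pi(W-\hat X-G)\Pi\|^6\leq C\sqrt\delta$.
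\end{itemize}
\end{proposition}

The second tool describes $X$ and its position relative to adapted and sparse vectors. Let $\fG_l$ be the $\sigma$-field generated by the couples in the first $l$ layers. We call a sequence of matrices $F=\sum_iu_iv_i^*$ \emph{flat} if the number of terms and the norms of the vectors are bounded, and $\sqrt N\|u_i\|_\infty\|v_i\|_\infty\to0$ for each $i$.

\begin{proposition}\label{prop-layers}
For each $M$ there is a deterministic sequence of partitions with the following properties.
\begin{itemize}
\item[(i)] If $F$ is flat, then $\|MF^{(l)}-F\|\to0$ and $M\|F^{(l)}\|_2^2-\|F\|_2^2\to0$.
\item[(ii)] For every complex polynomial $p$, $(\|p(X)\|-\|p(s)\|)_+\to0$ in probability.
\item[(iii)] Let $0\leq l<M$ and $n=o(N)$. For any strategy, any $\fG_l$-measurable subspace $\cV\subset\K^N$ of dimension at most $n$, and any $p\in\cP_M$,
\[
\max_{|S|\leq n}\big\|\Pi_{\cV+\K^S}\,(p-\tau_lp)(X)\,\Pi_{\cV+\K^S}\big\|\to0\quad\text{in probability.}
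\]
\end{itemize}
\end{proposition}

For the lower bound, we turn a scenario into a strategy. For the upper bound, we apply Proposition~\ref{prop-coupling} to the law conditioned on the rare event. The hubs have to be revealed first, and changing the order can create new exceptional rows. We therefore use the coupling twice. The first application selects hubs such that a few other rows can always be deleted without moving the spectrum. After the second application, we delete the new exceptional rows.

\section{Proof of Proposition~\ref{prop-coupling} (Coupling in Operator Norm)}
Part (i) is~\eqref{eq-DV} for linear $\varphi$. We need two further consequences of~\eqref{eq-DV}:
\begin{align}
\int|y|^2\,\dx|q_\alpha-\mu_\alpha|&\leq C(\sqrt{H_\alpha}+H_\alpha),\label{eq-pinsker}\\
\int|y|^2\I_{\{|y|>\ln N\}}\,\dx(q_\alpha+\mu_\alpha)&\leq C(H_\alpha+N^{-10}).\label{eq-tail}
\end{align}
The first is the weighted Pinsker inequality of Bolley and Villani~\cite{BV}. To prove it, let $|\varphi(y)|\leq|y|^2$. Sub-Gaussianity and~\eqref{eq-DV} give $\int\varphi\,\dx(q_\alpha-\mu_\alpha)\leq H_\alpha/t+Ct$ for $0<t\leq c$, and we optimize over $t$. For the second, take $\varphi(y)=c|y|^2\I_{\{|y|>\ln N\}}$. As $\sqrt{\delta N}\geq\ln N$, part (ii) follows from~\eqref{eq-tail} and Markov's inequality.

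\medskip
For (iii), we use the non-commutative Burkholder inequality of Junge and Xu~\cite{JX}. For self-adjoint matrix martingale differences $\Delta_\alpha$, it states that
\begin{equation}\label{eq-JX}
\E\Tr\Big(\sum_\alpha\Delta_\alpha\Big)^6\leq C\,\E\Tr\Big(\sum_\alpha\E_{\alpha-}\Delta_\alpha^2\Big)^3+C\sum_\alpha\E\Tr\Delta_\alpha^6,
\end{equation}
where $\E_{\alpha-}$ is the expectation given the past and $C$ does not depend on the dimension.

Let $\chi(y)=y\I_{\{|y|\leq\sqrt{\delta N}\}}$. For off-diagonal $\alpha$, set
\[
\mm'_\alpha:=\int\chi\,\dx(q_\alpha-\mu),\qquad Z_\alpha:=\chi(\xi_\alpha)-\chi(\xi^0_\alpha)-\mm_\alpha'.
\]
By~\eqref{eq-tail}, $|\mm_\alpha-\mm'_\alpha|\leq C(H_\alpha+N^{-10})/\sqrt{\delta N}$. Outside $T$, the absolute row sums of the tuple $(\mm-\mm')/\sqrt N$ are thus at most $C\sqrt\delta$, and so is the norm of its compression by $\Pi$. Since the coupling is maximal,~\eqref{eq-pinsker} bounds the conditional variance of $Z_\alpha$. Splitting at $\ln N$ and using~\eqref{eq-tail} bounds its sixth moment. We obtain
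\[
\E_{\alpha-}|Z_\alpha|^2\leq C(\sqrt{H_\alpha}+H_\alpha),\qquad
\E|Z_\alpha|^6\leq C\ln^6N+C\delta^2N^2(\E H_\alpha+N^{-10}).
\]

Let $\iota_\alpha$ be the indicator that, for both $a\in\alpha$, the sum of $H_{\alpha'}$ over the pairs $\alpha'\ni a$ up to and including $\alpha$ is at most $\delta N$. It is determined by the past, and $\sigma_a:=\frac1N\sum_{\alpha\ni a}\iota_\alpha H_\alpha\leq\delta$. Fix $j$ and $l$. For $\alpha=\{a<b\}\in\cL_l$, put
\[
\Delta_\alpha:=\iota_\alpha N^{-1/2}\big(Z_{j,\alpha}e_ae_b^*+\overline{Z_{j,\alpha}}e_be_a^*\big).
\]
The matrix $\sum_\alpha\E_{\alpha-}\Delta_\alpha^2$ is diagonal. By Cauchy--Schwarz, its $a$-th entry is at most $C(\sqrt{\sigma_a}+\sigma_a)\leq C\sqrt{\sigma_a}$. The first term on the right of~\eqref{eq-JX} is therefore at most $C\sqrt\delta\,\E\sum_a\sigma_a\leq C\kappa\sqrt\delta$. The second is at most $CN^{-1}\ln^6N+C\kappa\delta^2$. Hence $\E\|\sum_\alpha\Delta_\alpha\|^6\leq C\sqrt\delta$.

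On pairs disjoint from $T$, we have $\iota_\alpha=1$ and $\xi_\alpha-\xi^0_\alpha-\mm_\alpha=Z_\alpha+\mm'_\alpha-\mm_\alpha$. This proves the first bound in (iii). The second follows by summing over $l$, because the diagonal entries of $W$ outside $T$ are at most $\sqrt\delta$. \qed

\medskip
We record a concentration bound that requires no convexity.

\begin{corollary}\label{cor-conc}
For every $M$ and $\eta>0$ there are $c>0$ and $N_0$ such that
\[
\P(|F(X)-\E F(X)|>\eta)\leq\re^{-cN}
\]
for all $N\geq N_0$, all partitions, and all real functions $F$ that are $1$-Lipschitz for the operator norm.
\end{corollary}

\begin{proof}
By~\eqref{eq-norm}, it suffices to prove this with a median $\mathrm{med}\,F$ in place of the mean. If it fails, then, possibly after a change of sign, we find along a subsequence events $\{F>\mathrm{med}\,F+\eta\}$ of probability $\re^{-\kappa_NN}$ with $\kappa_N\to0$. Apply Proposition~\ref{prop-coupling} to the conditioned law, with $\delta=\max\{\sqrt{\kappa_N},1/\ln N\}$. With probability tending to one, $T$ is empty, $\|G\|_2=o(1)$, and the layers of $W$ and $W^0$ differ by $o(1)$ in norm. Thus $F(X)>\mathrm{med}\,F+\eta/2$ with probability tending to one under the original law, which is impossible.
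\end{proof}

\section{Proof of Proposition~\ref{prop-layers} (Freeness of the Layers)}
Assign each pair to a uniformly random layer, independently of everything else. We show that almost every resulting sequence of partitions has the required properties.

\medskip
\underline{Part (i):} Let $J$ be the all-ones matrix. By a net argument and Hoeffding's inequality, almost surely $\|MJ^{(l)}-J\|=O(\sqrt N)$, and every index lies in $(1+o(1))N/M$ pairs of each layer, uniformly. For $F=uv^*$, we have
\[
MF^{(l)}-F=\mathrm{diag}(u)\,(MJ^{(l)}-J)\,\mathrm{diag}(v)^*,
\]
which gives the first claim. The second follows because $M\|F^{(l)}\|_2^2-\|F\|_2^2=\Tr F^*(MF^{(l)}-F)$ and $F$ has bounded trace norm.

\medskip
\underline{Part (ii):} We combine three known results.
\begin{itemize}
\item Let $Z$ be a self-adjoint $n\times n$ matrix that is a constant plus a sum of independent centered self-adjoint matrices of norm at most $R$. Let $\sigma^2=\|\E(Z-\E Z)^2\|$, and let $\sigma_*^2$ be the largest variance of $\langle u,Zv\rangle$ over unit vectors. Outside an event of probability $n\re^{-t}$, the spectra of $Z$ and of the Gaussian matrix with the same mean and covariance are within Hausdorff distance $C(\sigma_*t^{1/2}+R^{1/3}\sigma^{2/3}t^{2/3}+Rt)$, see~\cite[Thm.~2.6]{BvH}.
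\item Almost surely, the spectrum of a self-adjoint matrix polynomial of degree one in independent GUE or GOE matrices eventually lies in any given neighborhood of its spectrum at $s$, see~\cite{HT,Schultz}.
\item If a sequence of tuples has this inclusion property for all such polynomials of degree one, then the $\limsup$ of the norm of any polynomial $p$ in it is at most $\|p(s)\|$. This is the linearization theorem of~\cite{HT}, see also~\cite[Sect.~7]{BBvH}.
\end{itemize}
Let $Z$ be a self-adjoint matrix polynomial of degree one in $X$, with the partition still random. It is a sum of independent terms indexed by the pairs. Its Gaussian model is the same polynomial in $kM$ independent GOE or GUE matrices with their diagonals removed. Restoring these diagonals changes the model by $o(1)$ in norm. Truncating the entries at $\ln N$ and recentering changes $Z$ and its model by $o(1)$. We then have $\sigma=O(1)$, $\sigma_*=O(N^{-1/2})$ and $R=O(N^{-1/2}\ln N)$, and we take $t=\ln^2N$. The Borel--Cantelli lemma and the three results give $\limsup\|p(X)\|\leq\|p(s)\|$ almost surely. Countably many polynomials suffice, so Fubini's theorem gives (ii) for almost every sequence of partitions. We fix one such sequence from now on.

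\medskip
\underline{Part (iii):} We prove (iii) together with
\begin{equation}\label{eq-condexp}
\big\|\E[p(X)|\fG_l]-(\tau_lp)(X)\big\|\to0\quad\text{in probability}
\end{equation}
by induction on the degree of the monomial $p$, for all $l$ at once. By~\eqref{eq-norm}, these convergences then hold in every $L^q$ with $q<\infty$. Both claims are trivial in degree zero.

For~\eqref{eq-condexp}, a leading factor in $\cP_l$ can be pulled out. We may thus assume that $p=xp'$ with $x=x_{j,l'}$ and $l'>l$. For deterministic unit vectors $u,v$,
\[
\langle u,p(X)v\rangle=\sqrt{M/N}\sum_{(a,b):\{a,b\}\in\cL_{l'}}\overline{u_a}\,\xi^0_{j,ab}\,(p'(X)v)_b .
\]
If $\xi$ has law $\mu$, $\zeta$ is one of its real coordinates and $F$ is a polynomial, Taylor's formula gives
\[
\big|\E[\zeta F(\xi)]-\beta^{-1}\E[\partial_\zeta F(\xi)]\big|\leq C\,\E\Big[(|\xi|+|\xi|^3)\sup_{0\leq t\leq1}\|\nabla^2F(t\xi)\|\Big].
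\]
We apply this to $\xi^0_{ab}$, which is independent of $\fG_l$, with $F=(p'(X)v)_b$. Let $\Xi$ be a large fixed power of $2+\|X\|+\max_\alpha|\xi^0_\alpha|$, so that $\E\Xi$ is at most a power of $\ln N$. The quantity inside the expectation on the right is at most
\[
\frac{C\Xi}{N}\Big(N^{-1/2}+\sum_{p''}\big(|(p''(X)v)_a|+|(p''(X)v)_b|\big)\Big),
\]
where $p''$ runs over the final segments of $p'$. We multiply by $N^{-1/2}|u_a|$ and sum over $a,b$. By Cauchy--Schwarz, the total error is at most $CN^{-1/2}\E[\Xi^2|\fG_l]$. The main term is
\[
\sum_{p'=p_1xp_2}\frac MN\sum_{(a,b):\{a,b\}\in\cL_{l'}}\overline{u_a}\,\E\Big[p_1(X)_{bb}(p_2(X)v)_a+\I_{\{\beta=1\}}p_1(X)_{ba}(p_2(X)v)_b\Big|\fG_l\Big].
\]
The second summand is negligible, because its sum over $a,b$ is at most $\|p_1(X)\|_2\|p_2(X)\|$ and $\|p_1(X)\|_2\leq\sqrt N\|p_1(X)\|$. For the first, the induction hypothesis (iii) with $l=0$ gives $\max_b|p_1(X)_{bb}-\tau(p_1)|\to0$. Each $a$ has $(1+o(1))N/M$ partners $b$. Using~\eqref{eq-condexp} for $p_2$, the main term thus equals $\sum\tau(p_1)\langle u,(\tau_lp_2)(X)v\rangle$ up to an error that tends to zero uniformly in $u,v$. Now~\eqref{eq-SD} gives~\eqref{eq-condexp} for $p$.

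To deduce (iii) for $p$, choose $\cC$ such that $\|X\|\leq\cC$ with probability at least $1-\re^{-N}$. Condition on $\fG_l$, on the event that the first $l$ layers have norm at most $\cC$. For unit vectors $u,v$, the quantity $\Re\langle u,p(X)v\rangle$ is a Lipschitz function of the remaining layers on $\{\|X\|\leq\cC\}$, with a uniform constant. Extend it to a globally Lipschitz function. By~\eqref{eq-norm}, this changes its conditional mean by $o(1)$, uniformly. By Corollary~\ref{cor-conc}, the extension is within $\eta$ of its conditional mean, except with conditional probability $\re^{-cN}$. We take a union bound over $S$, and over $u,v$ in a $1/4$-net of the unit sphere of $\cV+\K^S$. There are only $\re^{o(N)}$ choices, so (iii) follows from~\eqref{eq-condexp}. \qed

\section{Perturbations of Semicircular Families}\label{sect-det}
This section is deterministic. We use Hilbert space ultraproducts along a free ultrafilter $\omega$. A bounded sequence of self-adjoint tuples $Y^{(n)}$ defines a tuple $Y^\omega$ on the ultraproduct, and
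\begin{equation}\label{eq-ultra}
\Sigma(Y^\omega)=\lim_\omega\Sigma(Y^{(n)}).
\end{equation}
Indeed, $\|\varphi(P_i(Y^\omega))\|=\lim_\omega\|\varphi(P_i(Y^{(n)}))\|$ for every continuous $\varphi$. If a sequence is bounded in Hilbert--Schmidt norm, its ultraproduct is a Hilbert--Schmidt operator.

We set $\overline\Sigma(Y):=\Sigma(Y)\cup\Sigma_\infty$. A scenario is a finite-rank perturbation of an infinite multiple of $\hat s$, so $\overline\Sigma(Y)=\Sigma(Y)$ for scenarios by Weyl's theorem.

Borrowing a term from~\cite{Austin}, we call a family $x=(x_{j,l})$ of self-adjoint operators on a Hilbert space $\cH$ \emph{tempered} if $\|p(x)\|\leq\|p(s)\|$ for all complex polynomials $p$. It then defines a representation of $C^*(s)$, so that $\Sigma(\hat x)\subset\Sigma_\infty$. A \emph{filtration} for $x$ is a chain of closed subspaces $\cH_0\subset\dots\subset\cH_{M-1}$ with
\begin{equation}\label{eq-filt}
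\langle u,p(x)v\rangle=\langle u,(\tau_lp)(x)v\rangle\qquad(u,v\in\cH_l,\ p\in\cP_M).
\end{equation}
Since $\tau_l$ is a bimodule map, we can enlarge each $\cH_l$ to be invariant under $\cP_l$, and we always do so. The spaces $\cF_l\otimes\cR$ form a filtration for $s$.

We repeatedly use the following observation. Splitting off the last tensor factor gives
\begin{equation}\label{eq-root}
\cF\ominus\K\Omega\cong\cF\otimes\K^{kM},
\end{equation}
and this identifies the compression of $s$ with $s\otimes\Id$.

\begin{lemma}[Continuity]\label{lem-cont}
Let $x$ be tempered and let $\limsup_n\|p(x^{(n)})\|\leq\|p(s)\|$ for all complex $p$. Let $(v_i)$ and $(v_i^{(n)})$ be finite families of vectors with
\[
\langle v_i^{(n)},p(x^{(n)})v_{i'}^{(n)}\rangle\to\langle v_i,p(x)v_{i'}\rangle\qquad(p\in\cP_M).
\]
Append $e_1,\dots,e_h$ to each family. Let $Y=(0\oplus\hat x)+\sum_{i,i'}\gamma_{ii'}v_iv_{i'}^*$ be a self-adjoint tuple on $\K^h\oplus\cH$, and define $Y^{(n)}$ with the same coefficients $\gamma_{ii'}\in\K^k$. Then $\overline\Sigma(Y^{(n)})\to\overline\Sigma(Y)$ and $\limsup_n\|Y^{(n)}\|\leq\max\{\|Y\|,2\}$.
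\end{lemma}

\begin{proof}
For any $\omega$, the family $x^\omega$ is tempered. The invariant subspaces generated by $(v_i^\omega)$ and by $(v_i)$ are unitarily equivalent, because the moments agree. Together with $\K^h$, they reduce $Y^\omega$ and $Y$, and the two restrictions are unitarily equivalent. On the complements, the tuples equal $\hat x^\omega$ and $\hat x$, whose spectra lie in $\Sigma_\infty$ and whose norms are at most $2$. The claim follows from~\eqref{eq-ultra}.
\end{proof}

\begin{lemma}[Deletion]\label{lem-del}
For all $\cC,\eta>0$ there is $\eps>0$ with the following property. Let $Y$ be a self-adjoint $k$-tuple with $\|Y\|\leq\cC$. Let $\cT\neq0$ be a subspace such that $\|\Pi_\cT(p(Y)-\tau(p))\Pi_\cT\|\leq\eps$ for all monomials $p$ in $k$ variables of degree at most $1/\eps$. Then the compression $Y'$ of $Y$ to $\cT^\perp$ satisfies $d(\Sigma(Y),\overline\Sigma(Y'))\leq\eta$.
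\end{lemma}

\begin{proof}
Take an ultraproduct of counterexamples with $\eps\to0$. There, $\Pi_\cT p(Y)\Pi_\cT=\tau(p)\Pi_\cT$ for all $p$. The invariant subspace generated by $\cT$ is thus $\cF\otimes\cT$ with $M=1$, and $Y=(s\otimes\Id)\oplus Y''$. By~\eqref{eq-root}, $Y'$ has the same form, with the same $Y''$. Hence $\Sigma(Y)=\overline\Sigma(Y')$, which contradicts~\eqref{eq-ultra}.
\end{proof}

\begin{lemma}[Transfer to Fock space]\label{lem-fock}
Let $x$ be tempered with filtration $(\cH_l)$.
\begin{itemize}
\item[(i)] If $\cT\subset\cH_0$ is a closed subspace, then the compression of $x$ to $\cT^\perp$ is tempered, with filtration $(\cH_l\ominus\cT)$.
\item[(ii)] For finitely many $v_i\in\cH_{l_i}$, there are $v_i^{(n)}\in\cF_{l_i}\otimes\cR$ such that $\langle v_i^{(n)},p(s)v_{i'}^{(n)}\rangle\to\langle v_i,p(x)v_{i'}\rangle$ for all $p\in\cP_M$. The Gram matrix of the vectors with $l_i=0$ can be preserved exactly.
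\end{itemize}
\end{lemma}

\begin{proof}
(i) By~\eqref{eq-filt}, $\cT$ generates a copy of $\cF\otimes\cT$. Write $\cH=(\cF\otimes\cT)\oplus\cH''$. The space $\cH_l$ contains $\cF_l\otimes\cT$. By~\eqref{eq-filt}, a vector of $\cH_l$ that is orthogonal to $\cF_l\otimes\cT$ lies in $\cH''$. So the filtration splits along this decomposition. The claim now follows from~\eqref{eq-root}, which maps $\cF_l\ominus\K\Omega$ into $\cF_l\otimes\K^{kM}$.

(ii) Let $\cN_0=\cH_0$, and let $\cN_l$ be the orthogonal complement of $\cP_l(x)\cH_{l-1}$ in $\cH_l$. By~\eqref{eq-filt}, $\langle u,p(x)v\rangle=0$ whenever $u$ and $v$ lie in different spaces $\cN_l$. Moreover, $\cH_l$ is the closed span of the $\cP_l(x)\cN_{l'}$ with $l'\leq l$. It therefore suffices to treat vectors $v_1,\dots,v_q$ in a single $\cN_l$, and to use orthogonal subspaces of $\cR$ for different $l$.

The $C^*$-algebra $\mathcal A_l$ generated by $\cP_l(s)$ acts faithfully on $\cF_l$, since $\tau$ is faithful. As $x$ is tempered,
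\[
(p_{ii'}(s))_{i,i'}\mapsto\sum_{i,i'}\langle v_i,p_{ii'}(x)v_{i'}\rangle
\]
extends to a positive functional on the $q\times q$ matrices over $\mathcal A_l$. By the Hahn--Banach theorem, every positive functional is a weak-$*$ limit of finite sums of vector functionals of a faithful representation. Such a sum is given by a $q$-tuple in $\cF_l\otimes\cR$. This gives the convergence for $p\in\cP_l$, and hence for all $p$ by~\eqref{eq-filt}. If $\K=\R$, replace each approximating vector $v$ by $\Re v\oplus\Im v$.

Finally, a finite family in $\cR$ with Gram matrix $\Gamma_n\to\Gamma$ can be written as $V_n\Gamma_n^{1/2}$ with an isometry $V_n$. We replace it by $V_n\Gamma^{1/2}$.
\end{proof}

The last device also lets us change the Gram matrix of the vectors $\hb_{j,a}$ in a scenario from $\Gamma$ to any $\Gamma'\geq0$, keeping them orthogonal to the $f_i$. This changes $Y$ in norm by at most
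\begin{equation}\label{eq-gram}
\|\Gamma^{1/2}-\Gamma'^{1/2}\|\leq\|\Gamma-\Gamma'\|^{1/2}.
\end{equation}

\section{Proof of Theorem~\ref{thm-main}: Weak LDP Upper Bound}\label{sect-UB}
We prove Proposition~\ref{prop-UB}, passing to subsequences without changing notation. By~\eqref{eq-norm}, there is $\cC$ such that
\[
\cE:=\{\Sigma(W)\in\cO,\ \|W\|\leq\cC\}
\]
has probability at least $\re^{-\kappa N}$ along a subsequence. Fix $\eta\in(0,1/2)$. It suffices to obtain errors $O(\eta)$, with constants depending only on $\kappa$, $\cC$ and the model. Take $\eps$ from Lemma~\ref{lem-del}, an integer $M\geq\eta^{-2}$, and $\lambda=\eta^{-4}$.

\subsection{Selection of the Hubs}
Call a set $S\subset[N]$ \emph{bad} if $\|\Pi_S(p(W)-\tau(p))\Pi_S\|>\eps$ for some monomial $p$ of degree at most $1/\eps$.

\begin{lemma}\label{lem-hubs}
Along a subsequence, there are an integer $h\geq0$, numbers $t_N\to\infty$ with $t_N\leq\ln N$, and events $\cE_1\subset\cE$ with $\P(\cE_1)\geq\re^{-\kappa N-o(N)}$, on which no set of size less than $t_N$ that is disjoint from $[h]$ is bad. For the GOE and GUE, one can take $h=0$.
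\end{lemma}

\begin{proof}
Apply Propositions~\ref{prop-coupling} and~\ref{prop-layers} to $\P(\cdot|\cE)$, with one layer and a small constant $\delta$. With probability at least $1/2$, we have
\[
|T|\leq C/\delta,\qquad\|G\|_2+\|X\|\leq C,\qquad\|\Pi(W-X-G)\Pi\|\leq C\delta^{1/12},
\]
and $\|\Pi_S(p(X)-\tau(p))\Pi_S\|\leq\eps/4$ for all $|S|\leq\ln N$ and all monomials $p$ of degree at most $1/\eps$.

Set $\widetilde W=W-\Pi(W-X-G)\Pi$, and choose $\delta$ so that $\|p(W)-p(\widetilde W)\|\leq\eps/4$ for these monomials. The difference $\widetilde W-X$ is the sum of $\Pi G\Pi$ and a tuple of bounded norm and rank at most $2|T|$. Hence $\|p(\widetilde W)-p(X)\|_2$ is bounded independently of $N$. A bad set $S$ with $|S|\leq\ln N$ satisfies $\|\Pi_S(p(\widetilde W)-p(X))\Pi_S\|_2\geq\eps/2$ for one of finitely many $p$. Consequently, with conditional probability at least $1/2$, there are at most $n_0$ pairwise disjoint bad sets of size at most $\ln N$, where $n_0$ does not depend on $N$.

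List such sets greedily, taking at each step a smallest one that is disjoint from its predecessors, with a fixed rule for ties. The list has $\re^{O(\ln^2N)}$ possible values. We restrict to the most likely one. Along a subsequence, its length is constant and the size of each member is either constant or tends to infinity. The hubs are the union of the members of constant size. Let $t_N$ be the size of the next member, or $\ln N$ if there is none. The law of $W$ is invariant under permutations by Assumption~\ref{assu}(i), so we may relabel the hubs as $[h]$.

The estimates above also give $|\frac1N\Tr p(W)-\tau(p)|\leq\eps/2+o(1)$ with conditional probability at least $1/2$. In the Gaussian case, $\P(\cdot|\cE)$ is invariant under conjugation by a Haar orthogonal or unitary matrix. By concentration on the sphere and polarization, all entries of $p(W)-\frac1N\Tr p(W)$ are then at most $N^{-1/3}$, with conditional probability tending to one. On the intersection of these events, no set of size at most $\ln N$ is bad.
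\end{proof}

\subsection{The Cost of the Hubs}
Set
\[
V:=[N]\setminus[h],\qquad\delta:=t_N^{-1/2}\to0,\qquad R:=\delta^{-1/8}\to\infty .
\]
For $b\in V$, the vectors $z_b=(\xi_{j,ab})_{j\leq k,a\leq h}$ are independent with law $\mu^{\otimes h}$. On $\cE_1$, the set $K_0=\{b\in V:|z_b|>R\}$ has at most $kh\cC^2N/R^2=o(N)$ elements. It is therefore equal to a deterministic set, still called $K_0$, on an event $\cE_2\subset\cE_1$ with $\P(\cE_2)\geq\re^{-\kappa N-o(N)}$.

Let $\hb^N_{j,a}$ be the $a$-th column of $W_j$, restricted to $V\setminus K_0$. The Gram matrix of these vectors is $\Gamma_N=\frac1N\sum_{b\in V\setminus K_0}z_bz_b^*$, and $\|\Gamma_N\|\leq k\cC^2$ on $\cE_2$. For a rate function $\varphi$, let
\[
\varphi^\lambda(y):=\min_{y'}\{\varphi(y')+\lambda|y-y'|^2\},
\]
with the Hilbert--Schmidt norm in the case of matrices. This is a continuous function with $0\leq\varphi^\lambda\leq\varphi$. Define
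\[
\Phi_N:=(\Lambda_h^*)^\lambda(\Gamma_N)+\sum_{a\leq h}\psi_{\rm d}^\lambda(W_{aa})+\sum_{a\leq h}\ \sum_{b\in[h]\cup K_0,\ b>a}\psi^\lambda(W_{ab}).
\]
The terms of $\Phi_N$ are independent under $\P$. We claim that
\begin{equation}\label{eq-Phi}
\E\big[\re^{(1-\eta)N\Phi_N}\I_{\{\|\Gamma_N\|\leq k\cC^2\}}\big]\leq\re^{o(N)}.
\end{equation}
The factor involving $\Gamma_N$ is at most $\re^{o(N)}$ by continuity of $(\Lambda_h^*)^\lambda$ and Cram\'er's upper bound on compact sets. Next, $\psi^\lambda$ is homogeneous of degree two, so $N\psi^\lambda(W_{ab})=\psi^\lambda(\xi_{ab})$. Assumption~\ref{assu}(ii), applied to the closed set $\{\psi^\lambda\geq1\}$, gives $\P(\psi^\lambda(\xi_{12})\geq t^2)\leq\re^{-(1-o(1))t^2}$. Hence $\E\re^{(1-\eta)\psi^\lambda(\xi_{12})}<\infty$, and the same holds on the diagonal. There are $o(N)$ such factors, which proves~\eqref{eq-Phi}.

By~\eqref{eq-Phi}, there is a value of the first $h$ rows given which $\cE_2$ has probability at least $\exp(-\kappa N+(1-\eta)N\Phi_N-o(N))$. We fix this value. Let $\Q$ be the law of the block $W_V$ indexed by $V$, given these rows and $\cE_2$. Writing $\P$ also for the original law of this block, we have
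\begin{equation}\label{eq-split}
(1-\eta)\Phi_N+\frac1NH(\Q|\P)\leq\kappa+o(1).
\end{equation}

\subsection{The Clique and the Drift}
We apply Propositions~\ref{prop-coupling} and~\ref{prop-layers} to $\Q$, with $M$ layers and the present $\delta$. The block has size $N-h$, which only changes normalizations by a factor $1+O(1/N)$. For $0\leq l<M$, let $\cV_l$ be the span of the $\hb^N_{j,a}$ and of the eigenvectors belonging to the $\lceil\sqrt N\rceil$ eigenvalues of largest modulus of each $G_j^{(l')}$ with $l'\leq l$. This space is $\fG_l$-measurable. We use Proposition~\ref{prop-layers}(iii) with $n=N/R$.

By Markov's inequality, $\sum_\alpha H_\alpha\leq(1+\eta)H(\Q|\P)$ with probability at least $\eta/(1+\eta)$. Moreover, $\E|T|=O(\sqrt{t_N})$. The other assertions that we need are countably many convergences in probability. A diagonal argument thus provides one outcome for each large $N$ such that $W\in\cE_2$, $|T|<t_N-1$, the convergences in Proposition~\ref{prop-layers}(ii) and (iii) hold along these outcomes, and
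\begin{equation}\label{eq-budget}
\|\Pi(W_V-\hat X-G)\Pi\|\to0,\qquad\Phi_N+\frac1N\sum_{\alpha}\Lambda^*(\mm_\alpha)\leq\kappa+O(\eta).
\end{equation}
The sum runs over off-diagonal pairs in $V$, and its bound comes from~\eqref{eq-split}. In particular, $\|G\|_2\leq C$. From now on, everything is deterministic.

If $T$ is empty, add an index of $V$ to it. Let $W'$ be $W$ with the rows and columns in $T$ deleted. Since $T$ is not bad, Lemma~\ref{lem-del} gives
\begin{equation}\label{eq-Wprime}
d(\overline\Sigma(W'),\cO)\leq\eta .
\end{equation}
Let $\rho_a$ be the Euclidean norm of the $a$-th row of $G$, and set
\[
K:=\big(K_0\cup\{a\in V:\rho_a>R^2/\sqrt N\}\big)\setminus T,\qquad B:=V\setminus(K\cup T).
\]
Then $|K\setminus K_0|\leq CN/R^4$ and $|K\cup T|\leq N/R$ for large $N$. As $|z_b|\leq R$ outside $K_0$, we also have $\|\Pi_{K\cup T}\hb^N_{j,a}\|\to0$.

Define a self-adjoint tuple $U^N$ on $\K^{[h]\cup K}$ as follows. For $a\leq h$, its $(a,b)$ entry is $W_{ab}$ if $b\in[h]\cup(K\cap K_0)$, and zero otherwise. On $K\times K$, it agrees with $G$. Let $G_l$ be $G^{(l)}$ with the rows and columns in $T$ and the block $K\times K$ erased. These tuples have bounded Hilbert--Schmidt norm. By~\eqref{eq-budget},
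\[
W_j'=(0\oplus\Pi\hat X_j\Pi)+U_j^N+\sum_{a\leq h}\big(\hb^N_{j,a}e_a^*+e_a(\hb^{N}_{j,a})^*\big)+\sum_{l=1}^MG_{j,l}+o(1)
\]
in operator norm.

We now pass to an ultraproduct. Let $\cT$ and $\cK$ be the ultraproducts of $\K^T$ and $\K^K$. The family $X^\omega$ is tempered, and the ultraproducts of $\cV_l+\K^{K\cup T}$ generate a filtration for it. By Lemma~\ref{lem-fock}(i), its compression $x$ to $\cT^\perp$ is tempered, with a filtration $(\cH_l)$. The ultraproduct of $W'$ is
\begin{equation}\label{eq-limit}
Y_j^\omega=(0\oplus\hat x_j)+U^\omega_j+\sum_{a\leq h}(\hb_{j,a}e_a^*+e_a\hb_{j,a}^*)+\sum_{l=1}^Mg_{j,l},
\end{equation}
where $g_l$ and $\hb_{j,a}$ are the ultraproducts of $G_l$ and $\hb^N_{j,a}$. By~\eqref{eq-ultra} and~\eqref{eq-Wprime}, $d(\overline\Sigma(Y^\omega),\cO)\leq\eta$.

We have $\cK\subset\cH_0$, $\hb_{j,a}\in\cH_0\ominus\cK$ and $\Pi_\cK g_l\Pi_\cK=0$. For $l<M$, the range of $g_l$ lies in $\cH_l$. Indeed, $\|(\Id-\Pi_{\cV_l})G^{(l)}\|\leq CN^{-1/4}$, and erasing entries as above enlarges the range only by vectors of $\K^{K\cup T}$.

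\begin{lemma}\label{lem-drift}
Let $\cL_l'$ consist of the pairs in $\cL_l$ that avoid $T$ and are not contained in $K$. Then
\[
\frac{\beta M}{4}\|g_l\|_2^2\leq\lim_\omega\frac1N\sum_{\alpha\in\cL_l'}\Lambda^*(\mm_\alpha).
\]
\end{lemma}

\begin{proof}
An eigenvector of $g_{j,l}$ with nonzero eigenvalue is represented by a sequence $G_{j,l}u$ with $u$ bounded. The $a$-th coordinate of this vector is $O(\rho_a)$. It is thus $O(\sqrt\delta)$ on $K$ and $O(R^2/\sqrt N)$ on $B$, and it vanishes on $T$.

Let $\tilde g$ be a finite-rank spectral truncation of the tuple $g_l$. Since $R^2\sqrt\delta\to0$ and $R^4/\sqrt N\to0$, the tuple $F^\omega=\tilde g-\Pi_\cK\tilde g\Pi_\cK$ is represented by a flat self-adjoint sequence $F$. In particular, $\theta_\alpha=\beta M\sqrt NF_\alpha$ tends to zero uniformly. The inequality $\Lambda^*(\mm_\alpha)\geq\Re\langle\theta_\alpha,\mm_\alpha\rangle-\Lambda(\theta_\alpha)$ then gives
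\[
\frac1N\sum_{\alpha\in\cL'_l}\Lambda^*(\mm_\alpha)\geq\frac{\beta M}2\sum_j\Tr F_jG_{j,l}-(1+o(1))\frac{\beta M^2}{4}\|F^{(l)}\|_2^2 .
\]
By Proposition~\ref{prop-layers}(i), the right side converges along $\omega$ to $\frac{\beta M}{2}\sum_j\Tr F_j^\omega g_{j,l}-\frac{\beta M}4\|F^\omega\|_2^2$. As the truncation is removed, $F^\omega\to g_l$ in Hilbert--Schmidt norm, because $\Pi_\cK g_l\Pi_\cK=0$.
\end{proof}

Together with~\eqref{eq-budget}, the lemma yields
\begin{equation}\label{eq-total}
\lim_\omega\Big(\Phi_N+\frac1N\sum_{a<b\in K}\Lambda^*(\sqrt NU^N_{ab})\Big)+\frac{\beta M}4\sum_{l=1}^M\|g_l\|_2^2\leq\kappa+O(\eta).
\end{equation}

\subsection{Proof of Proposition~\ref{prop-UB}}
We turn~\eqref{eq-limit} into a scenario in four steps. Each changes $\overline\Sigma$ by $O(\eta)$.

\medskip
\underline{Finite rank:} By~\eqref{eq-total}, $\|g_M\|=O(M^{-1/2})=O(\eta)$, so we drop $g_M$. For $l<M$, replace $g_l$ by a finite-rank spectral truncation $\tilde g_l$ with $\|g_l-\tilde g_l\|\leq\eta/M$. Since $U^\omega$ is compact, there are orthonormal $u_1,\dots,u_q\in\cK$ such that its compression $\widetilde U$ to the span of the $e_a$ and $u_i$ is within $\eta$ of $U^\omega$. Replace $U^\omega$ by $\widetilde U$.

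\medskip
\underline{Transfer:} Apply Lemma~\ref{lem-fock}(ii) to the $u_i$, the $\hb_{j,a}$ and the eigenvectors of the $\tilde g_{j,l}$, and then apply Lemma~\ref{lem-cont}. With arbitrarily small changes to $\overline\Sigma$ and to the norms $\|\tilde g_l\|_2$, we may assume that $x=s$, that $\tilde g_l$ has range in $\cF_l\otimes\cR$, and that the $u_i$ and $\hb_{j,a}$ lie in $\cR$ and have their original inner products. We may also assume that the compression of $\tilde g_l$ to the span of the $u_i$ has norm at most $2\eta/M$. Subtract this compression, which does not increase $\|\tilde g_l\|_2$. Set $D_0=0$ and $D_l=M\tilde g_l$ for $1\leq l<M$.

\medskip
\underline{The clique:} Represent the $u_i$ by orthonormal vectors $u_i^N\in\K^K$. Let $\Gamma$ be the Gram matrix of the $\hb_{j,a}$. We can fix one $N$ for which
\begin{itemize}
\item $U^N$ is within $2\eta$ of the tuple that has the coefficients of $\widetilde U$ in the vectors $e_a,u_i^N$;
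\item $\|\Gamma_N-\Gamma\|\leq\eta^2$;
\item the bracket in~\eqref{eq-total} is within $\eta$ of its limit.
\end{itemize}
Enlarge $\cR$ by a new orthogonal summand. Extend $u_i^N\mapsto u_i$ to an isometry $\K^K\to\cR$ that sends the orthogonal complement of the $u^N_i$ into this summand. Let $(f_b)_{b\in K}$ be the images of the coordinate vectors, and let $U$ be the image of $U^N$. We use $U$ in place of $\widetilde U$, and set $m=|K|$ and $w=N^{-1/2}$. All conditions of Definition~\ref{def-scenario} now hold. The clique term of~\eqref{eq-cost} is exactly the sum over $K$ in~\eqref{eq-total}.

\medskip
\underline{The hubs:} Replace each hub entry of $U$ that comes from $W$ by a minimizer $y'$ in the definition of $\psi^\lambda$ or $\psi_{\rm d}^\lambda$. Replace $\Gamma$ by a minimizer $\Gamma'$ for $(\Lambda_h^*)^\lambda(\Gamma_N)$. Here $\Gamma'\geq0$, since $\Lambda_h^*$ is infinite on other matrices. The squared distances to the minimizers sum to at most $\Phi_N/\lambda=O(\eta^4)$. By~\eqref{eq-gram}, the tuple changes by $O(\eta)$, with a constant independent of $h$. The first line of~\eqref{eq-cost} is now at most $\Phi_N$.

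\medskip
By~\eqref{eq-total}, the resulting scenario has $\cost(Y)\leq\kappa+O(\eta)$, and $d(\Sigma(Y),\cO)=O(\eta)$. \qed

\section{Proof of Theorem~\ref{thm-main}: Weak LDP Lower Bound}\label{sect-LB}
We prove Proposition~\ref{prop-LB}, and may assume that $\cost(Y)<\infty$. We start with a standard approximation.

\begin{lemma}\label{lem-compact}
Let $\pi$ be a probability measure on a Euclidean space, and let $\varphi$ be a continuous map into another Euclidean space. Let $I$ be the Cram\'er transform of the law of $\varphi$ under $\pi$. If $I(y)<\infty$, there are compactly supported probability measures $\nu_n$ with $\int\varphi\,\dx\nu_n\to y$ and $H(\nu_n|\pi)\to I(y)$.
\end{lemma}

\begin{proof}
Let $I_0(y)$ be the infimum of $H(\nu|\pi)$ over compactly supported $\nu$ with $\int\varphi\,\dx\nu=y$. This function is convex. By the Gibbs variational principle and monotone convergence, its Legendre transform is $\ln\int\re^{\langle\theta,\varphi\rangle}\dx\pi$. By the Fenchel--Moreau theorem, $I$ is the lower semi-continuous envelope of $I_0$.
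\end{proof}

\underline{Reductions:} We may perturb $Y$ by an arbitrarily small amount in norm, at an arbitrarily small increase in cost. Since $\Lambda_h^*$ is convex and vanishes at $\Id$, we may assume by~\eqref{eq-gram} that $\Gamma$ is positive definite. By Lemma~\ref{lem-compact}, we may further assume that
\[
\Gamma=\int zz^*\,\nu(\dx z),\qquad U(f_i,f_{i'})=w\int y\,\nu_{ii'}(\dx y)\quad(i<i')
\]
for compactly supported laws $\nu$ and $\nu_{ii'}$. It then suffices to prove the bound with $H(\nu|\mu^{\otimes h})$ and $H(\nu_{ii'}|\mu)$ in place of the terms $\Lambda_h^*$ and $\Lambda^*$ in~\eqref{eq-cost}.

Since $D_l(f_i,f_{i'})=0$, each $D_{j,l}$ is a finite sum of terms $uv^*+vu^*$. Here $u$ is orthogonal to all $f_i$, and $v$ is either orthogonal to all $f_i$ or equal to one of them. By density, we may assume that each of these vectors is a finite sum
\begin{equation}\label{eq-polyvec}
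u=\sum_\gamma p_\gamma(s)\zeta_\gamma,\qquad p_\gamma\in\cP_l,\ \zeta_\gamma\in\cR_0,
\end{equation}
where $\cR_0\subset\cR$ is a finite-dimensional space containing the $f_i$ and $\hb_{j,a}$.

\medskip
\underline{The hubs:} Let $V=[N]\setminus[h]$. Choose consecutive disjoint blocks $K_1,\dots,K_m\subset V$ of size $n=\lfloor w\sqrt N\rfloor$, with union $K$. Consider the event that the first $h$ rows satisfy
\begin{gather*}
|W_{aa'}-U(e_a,e_{a'})|\leq\eps_N,\qquad|\sqrt n\,W_{ab}-U(e_a,f_i)|\leq\eps_N\quad(b\in K_i),\\
z_b\in\operatorname{supp}\nu\quad(b\in V\setminus K),\qquad\Big\|\frac1N\sum_{b\in V\setminus K}z_bz_b^*-\Gamma\Big\|\leq\eps_N,
\end{gather*}
where $z_b=(\xi_{j,ab})_{j\leq k,a\leq h}$ as before. If $\eps_N\to0$ slowly enough, this event has probability at least $\re^{-N(\Phi+o(1))}$, where $\Phi$ is the first line of the modified cost. For the first two conditions, this is Assumption~\ref{assu}(ii) with $t^2=N$ and $t^2=N/n$. For the last two, it follows from~\eqref{eq-DV} and the law of large numbers under $\nu$.

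Fix an arbitrary sequence of rows in this event. It remains to bound the conditional probability of $\{d(\Sigma(W),\Sigma(Y))<\eta\}$ from below by means of the second line of the cost.

Define a linear map $\iota:\cR_0\to\K^V$ as follows. It sends $f_i$ to $n^{-1/2}\I_{K_i}$, and $\hb_{j,a}$ to the $a$-th column of $W_j$ restricted to $V\setminus K$. It sends an orthonormal basis of the remaining part of $\cR_0$ to vectors with coordinates $\pm N^{-1/2}$. A typical choice of random signs makes $\iota$ asymptotically isometric, and we fix such a choice. If $\zeta$ is orthogonal to all $f_i$, then $\|\iota\zeta\|_\infty=O(N^{-1/2})$.

\medskip
\underline{The strategy:} We use $M$ layers on $V$. For $u$ as in~\eqref{eq-polyvec}, set $u^N=\sum_\gamma p_\gamma(X)\iota\zeta_\gamma$, which is $\fG_l$-measurable. Proposition~\ref{prop-layers}(iii), with $l=0$ and $\cV=\iota\cR_0$, gives
\begin{equation}\label{eq-moments}
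\langle u^N,p(X)v^N\rangle\to\langle u,p(s)v\rangle,\qquad\max_{|S|\leq N^{3/4}}\|\Pi_S(u^N-\iota\Pi_\cR u)\|\to0
\end{equation}
in probability, where $\Pi_\cR u=\sum_\gamma\tau(p_\gamma)\zeta_\gamma$.

If $u$ is one of the vectors in $D_{j,l}$ that are orthogonal to all $f_i$, we modify $u^N$. We set it to zero if its norm exceeds $\|u\|+1$. Otherwise, we erase the coordinates that lie in $K$ or exceed $N^{-1/3}$ in modulus. There are $O(N^{2/3})$ of them, so by~\eqref{eq-moments} the modification tends to zero in probability.

Form $D_l^N$ from these vectors and the $\iota f_i$ in the same way as $D_l$. The tuple $D_l^N$ is $\fG_l$-measurable and flat. It vanishes on $K\times K$, its entries are $O(N^{-7/12})$, and $\|D_l^N\|_2\to\|D_l\|_2$ boundedly in probability. We choose the following laws.
\begin{itemize}
\item For a pair $\alpha$ joining $K_i$ to $K_{i'}$ with $i<i'$, let $q_\alpha=\nu_{ii'}$.
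\item For any other $\alpha\in\cL_{l+1}$, let $q_\alpha$ be the exponential tilt of $\mu$ with mean $\sqrt N(D_l^N)_\alpha=O(N^{-1/12})$. It exists because $\nabla\Lambda$ is a local diffeomorphism at $0$, and it has $H_\alpha=\Lambda^*(\mm_\alpha)$.
\item On the diagonal, let $q_\alpha=\mu_{\rm d}$.
\end{itemize}
By Proposition~\ref{prop-layers}(i) and the expansion of $\Lambda^*$ at the origin,
\begin{equation}\label{eq-LBcost}
\frac1N\sum_\alpha\E H_\alpha\to w^2\sum_{i<i'}H(\nu_{ii'}|\mu)+\frac\beta{4M}\sum_{l=0}^{M-1}\|D_l\|_2^2 .
\end{equation}

\underline{The spectrum:} The laws $q_\alpha$ are uniformly sub-Gaussian, and $\sum_{\alpha\ni a}H_\alpha=O(N^{5/6})$ for every $a$. For $\delta=1/\ln|V|$, the set~\eqref{eq-T} is therefore empty with probability tending to one. Proposition~\ref{prop-coupling} gives $W_V=\hat X+G+o(1)$. By Proposition~\ref{prop-layers}(i),
\[
G=\sum_{i,i'}U(f_i,f_{i'})(\iota f_i)(\iota f_{i'})^*+\frac1M\sum_{l=0}^{M-1}D_l^N+o(1).
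\]
Up to an error that tends to zero in norm in probability, $W$ is thus obtained from~\eqref{eq-Y} by replacing $s$ with $X$ and each vector with its counterpart in $\K^V$. We apply Lemma~\ref{lem-cont} along almost surely convergent subsequences, using~\eqref{eq-moments} and Proposition~\ref{prop-layers}(ii). This gives $\overline\Sigma(W)\to\Sigma(Y)$ in probability.

By Proposition~\ref{prop-layers}(iii), the normalized traces of polynomials in $X$ converge to $\tau$. Perturbations of bounded rank or of vanishing norm do not affect this. Hence the empirical spectral measure of $P_i(W)$ converges to the law of $P_i(\hat s)$, whose support is $\Spec P_i(\hat s)$ because $\tau$ is faithful. It follows that $d(\Sigma(W),\overline\Sigma(W))\to0$, and so $\Sigma(W)\to\Sigma(Y)$ in probability under the strategy. The bound now follows from~\eqref{eq-DV},~\eqref{eq-chain} and~\eqref{eq-LBcost}. \qed

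\section{Discussion of the Rate Function}\label{sect-rate}
For a single polynomial, we write $r_\infty=\max\Sigma_\infty$.

\begin{proposition}\label{prop-rate}
The rate functions have the following properties.
\begin{itemize}
\item[(i)] $\cJ(\mathsf S)=\infty$ unless $\mathsf S\supset\Sigma_\infty$, and $\cJ(\mathsf S)=0$ if and only if $\mathsf S=\Sigma_\infty$.
\item[(ii)] For every scenario $Y$ and every $y\in[r_\infty,\max\Sigma(Y)]$, we have $\cI(y)\leq\cost(Y)$. In particular, $\cI$ is non-decreasing on $[r_\infty,\infty)$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) The first claim holds because $\Sigma(Y)\supset\Sigma_\infty$ for every scenario. The trivial scenario gives $\cJ(\Sigma_\infty)=0$. With one layer, $d(\Sigma(X),\Sigma_\infty)\to0$ in probability by Proposition~\ref{prop-layers}. Apply Corollary~\ref{cor-conc} to a Lipschitz extension of this function from a large ball. The diagonal of $W$ exceeds a fixed positive norm only with exponentially small probability. Hence $\P(d(\Sigma(W),\Sigma_\infty)>\eta)$ is exponentially small for every $\eta>0$, and $\cJ$ has no other zero.

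(ii) For $t\in[0,1]$, let $Y_t$ be the scenario with data $tU$, $tD_l$ and Gram matrix $(1-t)\Id+t\Gamma$. It depends continuously on $t$ by~\eqref{eq-gram}. By convexity and homogeneity, $\cost(Y_t)\leq\cost(Y)$. At $t=0$, the $\hb_{j,a}$ are orthonormal. Attaching the $e_a$ to the copies of Fock space that they generate under $\hat s$ reverses~\eqref{eq-root}, so $\Sigma(Y_0)=\Sigma_\infty$. By the intermediate value theorem, $\max\Sigma(Y_t)=y$ for some $t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-univ}]
(i) In the Gaussian case, Lemma~\ref{lem-hubs} lets us prove Proposition~\ref{prop-UB} with $h=0$. Then $U$ is supported on the span of the $f_i$, and the clique term of the cost equals $\frac\beta4\|U\|_2^2$. As $U$ is orthogonal to every $D_l$, replacing each $D_l$ by $D_l+U$ gives a scenario with $m=0$ that has the same tuple and the same cost. This proves the formula for $\cJ^{\rm G}$. The cost of a scenario with $h=m=0$ does not depend on the law of the entries, so $\cJ\leq\cJ^{\rm G}$.

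(ii) By (i), we only need to show $\cI^{\rm G}\leq\cI$. Sharpness gives $\Lambda^*(y)\geq\frac\beta2|y|^2$, and Chernoff's bound gives $\psi(y)\geq\frac\beta2|y|^2$. So every term of~\eqref{eq-cost} other than $\Lambda_h^*(\Gamma)$ dominates its Gaussian counterpart.

For $\Theta\geq0$, we can write $\re^{\langle z,\Theta z\rangle}=\E_g\re^{\Re\langle g,z\rangle}$ with a centered Gaussian vector $g$. By sharpness, $\int\re^{\langle z,\Theta z\rangle}\dx\mu^{\otimes h}$ is thus at most its Gaussian value. Let
\[
\Gamma_+:=\Gamma+(\Id-\Gamma)_+,\qquad\Theta:=\tfrac\beta2(\Id-\Gamma_+^{-1})\geq0 .
\]
This $\Theta$ attains the supremum in the Gaussian transform $\Lambda_h^{*,\rm G}(\Gamma_+)$, and $\Tr\Theta\Gamma=\Tr\Theta\Gamma_+$. Therefore $\Lambda_h^*(\Gamma)\geq\Lambda_h^{*,\rm G}(\Gamma_+)$.

Given a scenario $Y$, enlarge $\cR$ by an orthogonal summand, and add to the $\hb_{j,a}$ vectors of this summand with Gram matrix $(\Id-\Gamma)_+$. The new scenario $Y_+$ has Gaussian cost at most $\cost(Y)$, and $Y$ is a compression of $Y_+$. For a vector $v$ of the smaller space,
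\[
\langle v,A(Y_+)v\rangle=\langle v,A(Y)v\rangle,\qquad\|B(Y_+)v\|\geq\|B(Y)v\|.
\]
Hence $\max\Sigma(Y_+)\geq\max\Sigma(Y)\geq r_\infty$. Proposition~\ref{prop-rate}(ii) for the Gaussian law now gives $\cI^{\rm G}(\max\Sigma(Y))\leq\cost(Y)$. Since $\cI^{\rm G}$ is lower semi-continuous,~\eqref{eq-J} yields $\cI^{\rm G}\leq\cI$.

(iii) The first two rows of a symmetric Rademacher matrix agree with probability $2^{-N}$. If this happens for both matrices, then $\lambda_1(P(W))=0$. Thus $\cI(0)\leq\ln4$.

For the GOE, suppose that $\lambda_1(P(W))>-\eps^2$ and $\|W\|\leq\cC$. Then some $u$ in a fixed $\eps/\cC$-net of the sphere satisfies $\|W_ju\|\leq2\eps$ for $j=1,2$. For fixed $u$, the vectors $W_ju$ are independent and Gaussian with covariance at least $\Id/N$. The probability of this event is therefore at most $(3\cC/\eps)^N(C\eps)^{2N}$. Letting $\eps\to0$ and then $\cC\to\infty$, and using~\eqref{eq-norm}, gives $\cI^{\rm G}(0)=\infty$.
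\end{proof}

\begin{remark}
Assumption~\ref{assu}(ii) cannot be replaced by sub-Gaussianity. Take one real matrix with standard Gaussian off-diagonal entries. Let $\mu_{\rm d}$ have mass $\re^{-\gamma t_n^2}$ at large points $t_n$ with $t_{n+1}/t_n\to\infty$, and the remaining mass at $0$. Along $N=\lfloor t_n^2/9\rfloor$, we have $\P(\lambda_1\geq3)\geq\re^{-9\gamma(N+1)}$. Along $N=\lfloor t_nt_{n+1}\rfloor$, the diagonal is $o(1)$ outside an event of superexponentially small probability. Gaussian concentration then gives $\P(\lambda_1>5/2)\leq\re^{-cN}$ with $c$ independent of $\gamma$. For $9\gamma<c$, these two bounds exclude an LDP with speed $N$.
\end{remark}

\end{document}
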